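\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Commensurators of word hyperbolic subgroups\\ of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple real Lie group with trivial centre and no compact factors, and let $X$ be its symmetric space. The \emph{commensurator} of a subgroup $\Gamma<G$ is
\[
C(\Gamma)=\{g\in G : \Gamma\cap g\Gamma g^{-1}\text{ has finite index in }\Gamma\text{ and in }g\Gamma g^{-1}\}.
\]
Margulis \cite{Ma} proved that a lattice with dense commensurator is arithmetic. The \emph{Greenberg--Shalom question} asks whether finite covolume can be moved from the hypothesis to the conclusion: is every discrete Zariski dense subgroup with dense commensurator an arithmetic lattice? See \cite{BFMV} for its history and consequences.

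For finitely generated groups the answer is known in two Lie groups, by work of Greenberg \cite{Gr}, Leininger, Long and Reid \cite{LLR}, and Mj \cite{Mj1}.

\begin{theorem}\label{known}
A finitely generated, discrete, Zariski dense subgroup of the real Lie group $\PSL(2,{\bf R})$ or $\PSL(2,{\bf C})$ is a lattice or has discrete commensurator.
\end{theorem}

For general $G$ the answer is positive when the limit set of $\Gamma$ is not full \cite{Gr,Mj1}, and when $\Gamma$ is a normal subgroup of a lattice \cite{KM,FMV}. The Kleinian case of Theorem \ref{known} rests on tameness, the covering theorem and ending laminations, none of which is available in higher dimensions.

We treat word hyperbolic subgroups of an arbitrary $G$. They need not lie in a lattice, and nothing is assumed about their limit sets. Call $\Gamma$ \emph{undistorted} if an orbit map $\Gamma\to X$ is a quasi-isometric embedding. If $G$ has rank one, a \emph{Cannon--Thurston map} is a continuous $\Gamma$--equivariant map $\partial\Gamma\to\partial X$. Surface groups will always be closed surface groups.

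\begin{theorem}\label{main}
Let $\Gamma<G$ be discrete, Zariski dense and word hyperbolic, and suppose that $C(\Gamma)$ is dense. Then $\Gamma$ is an arithmetic lattice in each of the following cases.
\begin{enumerate}
\item[(a)] $\Gamma$ has no nontrivial unipotent elements, and is not virtually a free product of cyclic groups and surface groups.
\item[(b)] $\Gamma$ is undistorted.
\item[(c)] $G$ has rank one, $\Gamma$ has a Cannon--Thurston map, and $\Gamma$ is not virtually free.
\end{enumerate}
\end{theorem}

When $G$ is simple, $C(\Gamma)$ is either discrete or dense, so in these cases it is discrete unless $\Gamma$ is an arithmetic lattice. Part (a) is a counterpart, in every $G$, of \cite[Theorem 3.1]{LLR}. It also holds for groups that are hyperbolic relative to virtually abelian subgroups (Theorem \ref{relhyp}). A finitely generated Kleinian group without parabolics is word hyperbolic and has a Cannon--Thurston map \cite{Mj2}. So part (c) contains the discreteness statement of \cite[Theorem 1.2]{LLR}, and proves it without knowing which points the map identifies.

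The main tool is a criterion valid for every finitely generated group. Informally, a subgroup $\Lambda<C(\Gamma)$ has \emph{bounded average distortion} if its elements are induced by maps, between finite covers of a fixed finite graph, whose average stretching of edges is uniformly bounded. The definition is in \S\ref{S:distortion}.

\begin{theorem}\label{criterion}
Let $\Gamma<G$ be finitely generated, discrete and Zariski dense, and let $\Gamma<\Lambda<C(\Gamma)$. If $\Lambda$ has bounded average distortion, then $\Gamma$ is a lattice in the closure of $\Lambda$.
\end{theorem}

Average distortion was introduced by Lazarovich, Krishna and Mj \cite{LKM}. They bounded it for residually finite \emph{rigid} hyperbolic groups, meaning one-ended hyperbolic groups whose boundary has no cut pair, and their theorem is an essential input here. Fundamental groups of closed negatively curved manifolds of dimension at least three are rigid, as are infinite hyperbolic groups with property (T). We bound average distortion for a class of undistorted groups which includes the hyperbolic and the cocompactly cubulated ones. In both situations we obtain more than discreteness, and unipotent elements are allowed.

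\begin{corollary}\label{finiteindex}
Let $G$ be simple and let $\Gamma<G$ be discrete and Zariski dense. Suppose that $\Gamma$ is a rigid hyperbolic group, or that $\Gamma$ is undistorted and acts geometrically on a proper injective metric space. Then $[C(\Gamma):\Gamma]<\infty$ or $\Gamma$ is an arithmetic lattice.
\end{corollary}

Groups that split are handled in the spirit of \cite{LLR}, by finding a family of objects that is preserved by $C(\Gamma)$ and finite modulo $\Gamma$. Our families come from the Grushko and JSJ decompositions. The groups excluded in (a) are the ones found by Lazarovich, Margolis and Mj \cite{LMM} in their study of commensurated hyperbolic subgroups of hyperbolic groups.

We do not settle the Greenberg--Shalom question in general. In particular it remains open for distorted free groups, and for distorted surface groups without a Cannon--Thurston map. Our last result shows that free groups behave in a way that has no analogue in dimension three. There, a Zariski dense finitely generated Kleinian group of infinite covolume has infinite index in its commensurator only if it is a virtual fibre \cite{LLR,Mj1}. It is therefore always commensurable with a normal subgroup of its commensurator.

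\begin{theorem}\label{example}
For some $G$, an irreducible arithmetic lattice in $G$ contains a finitely generated, free, Zariski dense subgroup $\Gamma$ of infinite index such that the indices $[\Gamma:\Gamma\cap g\Gamma g^{-1}]$, $g\in C(\Gamma)$, are unbounded. In particular, $\Gamma$ is not commensurable with a normal subgroup of $C(\Gamma)$.
\end{theorem}

\section{Distortion, Splittings and Cannon--Thurston Maps}

This section collects the results we quote and establishes the facts about commensurations used in \S\ref{S:proof}.

\subsection{}\label{S:basic}

We identify $G$ with the identity component of $\Aut(\mathfrak g)$. The Zariski topology and the word ``unipotent'' refer to this representation. Fix a point $o\in X$, and write $d$ for the metric on $X$.

If a closed subgroup of $G$ contains a Zariski dense subgroup, then its Lie algebra is an ideal. This gives the alternative ``discrete or dense'' when $G$ is simple. We will also use repeatedly that for $f\in C(\Gamma)$,
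\begin{equation}\label{cosets}
\Gamma f\Gamma\text{ is a finite union of cosets }\Gamma h\text{ with }h\in C(\Gamma).
\end{equation}

We need the following form of superrigidity.

\begin{theorem}\label{superrigid}
Let $Q$ be an arithmetic lattice in a noncompact simple Lie group with trivial centre. Let $\Delta<C(Q)$ be finitely generated and contain $Q$ with infinite index. Then the image of every finite-dimensional real representation of $\Delta$ has Zariski closure with semisimple identity component.
\end{theorem}

Indeed, by a lemma of Venkataramana \cite[Lemma 2.8]{LZ}, $\Delta$ is commensurable with an $S$--arithmetic group. Its rank is at least two because $[\Delta:Q]=\infty$, and the conclusion for such groups is a theorem of Margulis \cite[Chapter VIII]{Ma}.

\subsection{}\label{S:distortion}

Let $\Gamma<G$ have a finite symmetric generating set $T$, with word metric $d_T$, and put $M=\max_{s\in T}d(o,so)$. A \emph{model} for $g\in C(\Gamma)$ consists of a finite index subgroup $\Gamma'<\Gamma\cap g^{-1}\Gamma g$ and a map $\Phi:\Gamma\to\Gamma$ such that
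\[
\Phi(\gamma x)=g\gamma g^{-1}\Phi(x)\qquad(\gamma\in\Gamma',\ x\in\Gamma).
\]
Its \emph{average distortion} is
\[
\frac1{[\Gamma:\Gamma']}\sum_{x\in\Gamma'\backslash\Gamma}\ \sum_{s\in T}d_T\bigl(\Phi(x),\Phi(xs)\bigr).
\]
A subgroup $\Lambda<C(\Gamma)$ has \emph{bounded average distortion} if there is a constant $A$ such that every $g\in\Lambda$ has a model of average distortion at most $A$.

Let $\Gamma$ be a residually finite rigid hyperbolic group. Theorem A of \cite{LKM} provides a finite index subgroup $\dot\Gamma$ and a constant with the following property: every injective homomorphism from a finite index subgroup of $\dot\Gamma$ to $\Gamma$ admits an equivariant self-map of the Cayley graph whose average distortion is at most that constant. Finitely generated linear groups are residually finite, so taking $\Gamma'=\dot\Gamma\cap g^{-1}\Gamma g$ gives the following.

\begin{theorem}[Lazarovich--Krishna--Mj]\label{LKM}
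If $\Gamma<G$ is a rigid hyperbolic group, then $C(\Gamma)$ has bounded average distortion.
\end{theorem}

A metric space $Y$ is \emph{injective} if every $1$--Lipschitz map from a subset of a metric space to $Y$ has a $1$--Lipschitz extension. Hyperbolic groups \cite{La} and cocompactly cubulated groups \cite{CCGHO} act geometrically on proper injective spaces. Let $\Delta(Y)$ be the set of functions $f:Y\to{\bf R}$ satisfying $f(y)+f(y')\ge d_Y(y,y')$ for all $y,y'$. If $Y$ is injective, there is a map $p:\Delta(Y)\to Y$ that commutes with the isometries of $Y$ and satisfies
\[
d_Y(p(f),p(f'))\le\sup|f-f'|.
\]
This is a construction of Dress; see \cite[\S3]{La}.

\begin{proposition}\label{undistorted}
If $\Gamma<G$ is undistorted and acts geometrically on a proper injective space $Y$, then $C(\Gamma)$ has bounded average distortion.
\end{proposition}

\begin{proof}
Fix $y_0\in Y$. There is a constant $K$ with
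\[
d_Y(\gamma y_0,\gamma'y_0)\le K\,d(\gamma o,\gamma'o)+K\qquad(\gamma,\gamma'\in\Gamma).
\]
Given $g\in C(\Gamma)$, let $\Gamma'=\Gamma\cap g^{-1}\Gamma g$ and choose representatives $x_i$ for $\Gamma'\backslash\Gamma$. Define $\Psi(\gamma x_i)=g\gamma g^{-1}$ for $\gamma\in\Gamma'$. The distance $d(\Psi(x)o,gxo)$ takes only finitely many values. So for some $c\geq0$, which depends on $g$,
\[
d_Y(\Psi(z)y_0,\Psi(z')y_0)\le KM\,d_T(z,z')+c\qquad(z,z'\in\Gamma).
\]
We use $p$ to remove the constant $c$. For $x\in\Gamma$ set
\[
f_x(y)=c+\inf_{z\in\Gamma}\bigl(d_Y(y,\Psi(z)y_0)+KM\,d_T(x,z)\bigr).
\]
The preceding inequality shows that $f_x\in\Delta(Y)$. Moreover $\sup|f_x-f_{x'}|\le KM\,d_T(x,x')$, and $f_{\gamma x}(g\gamma g^{-1}y)=f_x(y)$ for $\gamma\in\Gamma'$. Hence $x\mapsto p(f_x)$ is equivariant and $KM$--Lipschitz.

Let $R$ be such that $\Gamma y_0$ is $R$--dense in $Y$. Choose $\Phi(x_i)\in\Gamma$ with $\Phi(x_i)y_0$ within $R$ of $p(f_{x_i})$, and extend $\Phi$ equivariantly. Then $d_Y(\Phi(x)y_0,\Phi(xs)y_0)\le KM+2R$ for all $x\in\Gamma$ and $s\in T$. Since the action is proper, $d_T(\Phi(x),\Phi(xs))$ is bounded independently of $g$.
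\end{proof}

\subsection{}\label{S:splittings}

For a subgroup $P<\Gamma$, let $C_P$ be the group of those $g\in C(\Gamma)$ for which $gPg^{-1}$ is commensurable with $P$. Call $P$ \emph{distinguished} if
\[
C(\Gamma)=\Gamma F\,C_P\quad\text{for some finite set }F\subset C(\Gamma).
\]
Equivalently, the commensurability classes of the groups $gPg^{-1}$, $g\in C(\Gamma)$, form finitely many $\Gamma$--orbits. This is unaffected by replacing $P$ with a finite index subgroup.

A torsion-free hyperbolic group has a Grushko decomposition as a free product of a free group and finitely many one-ended quasiconvex subgroups. We call the latter its \emph{one-ended factors}.

Suppose that $P$ is torsion-free, one-ended and hyperbolic, and is neither rigid nor a surface group. Bowditch \cite{Bo} constructs from the topology of $\partial P$ a tree on which $P$ acts with finite quotient and no fixed point. The action extends to all homeomorphisms of $\partial P$. Edge stabilizers are infinite cyclic, vertex stabilizers are quasiconvex, and some vertex stabilizer is non-elementary.

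\begin{lemma}\label{distinguished}
Let $\Gamma<G$ be torsion-free and hyperbolic, and let $P$ be a one-ended factor.
\begin{enumerate}
\item $P$ is distinguished.
\item If $P$ is neither rigid nor a surface group, then $P$ contains a distinguished infinite cyclic subgroup, and a distinguished non-elementary quasiconvex subgroup of infinite index.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g\in C(\Gamma)$. The group $gPg^{-1}\cap\Gamma$ is one-ended, so it lies in a conjugate $P'$ of a one-ended factor. Likewise $g^{-1}P'g\cap\Gamma$ lies in such a conjugate $P''$. Since $P''$ meets $P$ nontrivially, $P''=P$. Thus $gPg^{-1}$ is commensurable with $P'$.

(2) An element $g\in C_P$ induces a homeomorphism of $\partial P$, and hence an automorphism $g_*$ of Bowditch's tree. We have $g_*\gamma g_*^{-1}=g\gamma g^{-1}$ for $\gamma$ in a finite index subgroup of $P$. So if $E$ is the stabilizer in $P$ of an edge or vertex $\sigma$, then $gEg^{-1}$ is commensurable with the stabilizer of $g_*\sigma$. The quotient of the tree is finite, so $C_P\subset PF'C_E$ for a finite set $F'\subset C_P$. By (1), $C(\Gamma)=\Gamma FPF'C_E$, and (\ref{cosets}) shows that $E$ is distinguished. It has infinite index in $P$ because $P$ fixes no point of the tree.
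\end{proof}

\subsection{}\label{S:CT}

Suppose that $G$ has rank one, that $\Gamma<G$ is discrete, Zariski dense and hyperbolic, and that $\pi:\partial\Gamma\to\partial X$ is a Cannon--Thurston map. Write $\gamma^\pm\in\partial\Gamma$ for the fixed points of an element of infinite order. The group $C(\Gamma)$ acts on $\partial\Gamma$ by homeomorphisms, and $g\gamma^+=(g\gamma g^{-1})^+$ whenever $g\gamma g^{-1}\in\Gamma$. Call $\xi\in\partial\Gamma$ \emph{simple} if $\pi^{-1}(\pi(\xi))=\{\xi\}$.

\begin{lemma}\label{CT}
\begin{enumerate}
\item If $\gamma\in\Gamma$ is loxodromic on $X$, then $\gamma^\pm$ are simple. Simple points are dense in $\partial\Gamma$.
\item The map $\pi$ is $C(\Gamma)$--equivariant.
\item If $\xi$ is simple and $\pi(\xi_n)\to\pi(\xi)$, then $\xi_n\to\xi$. In particular, if $g_n\in C(\Gamma)$ tends to the identity in $G$, then $g_n\xi\to\xi$.
\end{enumerate}
\end{lemma}

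\begin{proof}
Let $z_\pm\in\partial X$ be the attracting and repelling points of $\gamma$. The image of $\pi$ is infinite, so there is $\eta\ne\gamma^\pm$ with $\pi(\eta)\ne z_\pm$. Applying $\gamma^{\pm n}$ to $\eta$ gives $\pi(\gamma^\pm)=z_\pm$. If $\pi(\xi)=z_+$ and $\xi\ne\gamma^+$, then $\gamma^{-n}\xi\to\gamma^-$, which gives the contradiction $z_+=z_-$. So $\gamma^+$ is simple, and similarly so is $\gamma^-$. These points form a nonempty $\Gamma$--invariant set, which is therefore dense.

For $g\in C(\Gamma)$, choose $m>0$ with $g\gamma^mg^{-1}\in\Gamma$. Then $\pi(g\gamma^+)$ is the attracting point $gz_+$ of this element. Part (2) follows by continuity, and (3) follows from compactness of $\partial\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

By the theorem of Margulis, it is enough in each case to show that $\Gamma$ is a lattice. We begin with Theorem \ref{criterion}, which is used in all three.

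\subsection{The case of bounded average distortion.}

The proof has two steps. First we show that the finite sets $\Gamma\backslash\Gamma g\Gamma$, $g\in\Lambda$, keep half of their mass in a fixed compact subset of $\Gamma\backslash G$. Then we use this to produce a square-integrable constant function. The unitary representation in the second step is of the kind used for commensurators of lattices by Shalom \cite{Sh}.

\begin{proof}[Proof of Theorem \ref{criterion}]
For each $g\in\Lambda$ choose a model $(\Gamma_g,\Phi_g)$ of average distortion at most $A$, and define
\[
u_g(x)=x^{-1}g^{-1}\Phi_g(x)\in\Lambda.
\]
By equivariance, $u_g$ is a function on the finite set $\Gamma_g\backslash\Gamma$, which we give the uniform probability measure. For $s\in T$ we have
\[
s\,u_g(xs)=u_g(x)\,\Phi_g(x)^{-1}\Phi_g(xs).
\]
So the mean of $d\bigl(s\,u_g(xs)o,\,u_g(x)o\bigr)$ is at most $MA$, and for every $D>0$,
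\begin{equation}\label{markov}
\operatorname{Prob}\bigl\{x : d\bigl(s\,u_g(xs)o,\,u_g(x)o\bigr)>D\bigr\}\le MA/D.
\end{equation}

\medskip
\noindent{\bf Claim 1:} \emph{There is $R$ such that, for every $g\in\Lambda$, we have $d(o,u_g(x)o)\le R$ with probability at least $1/2$.}

\medskip
\noindent{\bf Proof of Claim 1:} Otherwise, choose $g_n$ for which this fails with $R=n$. Let $\nu_n$ be the distribution of $u_{g_n}(x)o$. After passing to a subsequence, $\nu_n$ converges to a probability measure $\nu$ on the visual compactification $\overline X$, and $\nu(\partial X)\ge1/2$. We show that $\nu|_{\partial X}$ is $\Gamma$--invariant.

Let $f$ be continuous on $\overline X$, with $|f|\le1$. Let $\chi_r$ be the continuous function on $\overline X$ which is $0$ within distance $r$ of $o$, is $1$ beyond distance $2r$, and is affine in $d(o,\cdot)$ in between. Put $f_r=f\chi_r$ and
\[
\omega(r,D)=\sup\{|f_r(y)-f_r(y')| : y,y'\in X,\ d(y,y')\le D\}.
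\]
Two sequences at bounded distance from each other have the same limit points in $\partial X$, and $\chi_r$ is $1/r$--Lipschitz. Hence $\omega(r,D)\to0$ as $r\to\infty$ with $D$ fixed.

The map $x\mapsto xs$ permutes $\Gamma_{g_n}\backslash\Gamma$, so $s_*\nu_n$ is the distribution of $s\,u_{g_n}(xs)o$. Applying (\ref{markov}) and letting $n\to\infty$ gives
\[
\Bigl|\int f_r\,d(s_*\nu)-\int f_r\,d\nu\Bigr|\le\omega(r,D)+2MA/D.
\]
Now let $r\to\infty$, and then $D\to\infty$. Since $\chi_r$ tends pointwise to the indicator function of $\partial X$, the measure $\nu|_{\partial X}$ is invariant under each $s\in T$.

Sending a point of $\partial X$ to its stabilizer is an equivariant Borel map to a finite union of flag varieties $G/Q$, with $Q$ a proper parabolic subgroup. So $\Gamma$ preserves a probability measure on some $G/Q$. The stabilizer of a probability measure on a real projective space is algebraic \cite[\S3.2]{Zi}, so this measure is $G$--invariant. No such measure exists, and the claim follows.

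\medskip
Let $H$ be the closure of $\Lambda$, and let $m$ be a left Haar measure on $H$. For a measurable function $f$ on $H$ that is left invariant under a finite index subgroup $\Gamma'<\Gamma$, put
\[
\|f\|^2=\frac1{[\Gamma:\Gamma']}\int_{\Gamma'\backslash H}|f|^2\,dm.
\]
This does not depend on $\Gamma'$. Let $\mathcal H$ be the completion of the space of such functions of finite norm. The group $\Lambda$ acts on $\mathcal H$ on the right by $f^g(y)=f(gy)$. A change of variables gives
\[
\|f^g\|^2=\kappa(g)\|f\|^2,\qquad \kappa(g)=\frac{[\Gamma:g\Gamma_gg^{-1}]}{[\Gamma:\Gamma_g]}.
\]
In particular $\kappa:\Lambda\to{\bf R}_{>0}$ is a homomorphism.

\medskip
\noindent{\bf Claim 2:} \emph{$\mathcal H$ contains a nonzero $\Lambda$--invariant vector.}

\medskip
\noindent{\bf Proof of Claim 2:} The set $\Omega=\{h\in H:d(o,ho)\le R\}$ is compact and symmetric. Let $V$ be a compact neighbourhood of the identity in $H$ that injects into $\Gamma\backslash H$. Let $f_1,f_2\in\mathcal H$ be the indicator functions of $\Gamma\Omega V$ and $\Gamma V$. Since $gx=\Phi_g(x)u_g(x)^{-1}$, Claim 1 shows that $gx\in\Gamma\Omega$ for at least half of the $x\in\Gamma_g\backslash\Gamma$. Therefore
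\begin{equation}\label{coefficient}
\langle f_1^g,f_2\rangle=\frac1{[\Gamma:\Gamma_g]}\sum_{x\in\Gamma_g\backslash\Gamma}\int_Vf_1(gxy)\,dm(y)\ \ge\ \frac{m(V)}2
\end{equation}
for all $g\in\Lambda$. By the Cauchy--Schwarz inequality $\kappa$ is bounded away from zero. Hence $\kappa=1$ and the action is unitary. The vector $f$ of least norm in the closed convex hull of $\{f_1^g:g\in\Lambda\}$ is invariant, and it is nonzero by (\ref{coefficient}). This proves the claim.

\medskip
Orthogonal projection to the $\Gamma$--invariant vectors sends each $L^2(\Gamma'\backslash H)$ into $L^2(\Gamma\backslash H)$, by averaging. Since the latter space is complete, it contains $f$. Thus $f$ is a locally square-integrable function on $H$, invariant under left translation by the dense subgroup $\Lambda$. So $f$ is a nonzero constant, and $m(\Gamma\backslash H)<\infty$.
\end{proof}

Theorem \ref{main}(b) follows from Proposition \ref{undistorted} by taking $\Lambda=C(\Gamma)$. Corollary \ref{finiteindex} follows in the same way from Theorem \ref{LKM} and Proposition \ref{undistorted}, since $C(\Gamma)$ is then discrete or dense.

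\subsection{The case that $\Gamma$ is not virtually a free product of cyclic and surface groups.}

Throughout this subsection $\Gamma<G$ is discrete and Zariski dense, and $C(\Gamma)$ is dense. Passing to a finite index subgroup does not change $C(\Gamma)$, so by Selberg's lemma we also assume that $\Gamma$ is torsion-free.

\begin{lemma}\label{centralizer}
There is no decomposition $C(\Gamma)=\Gamma FZ$ in which $F\subset C(\Gamma)$ is finite and $Z$ centralizes a nontrivial element $c\in\Gamma$.
\end{lemma}

\begin{proof}
Suppose there is, and choose $k>0$ with $fc^kf^{-1}\in\Gamma$ for all $f\in F$. Then every $C(\Gamma)$--conjugate of $c^k$ lies in $\Gamma$. These conjugates generate a nontrivial discrete group whose normalizer is closed and dense. But a discrete normal subgroup of $G$ is central, hence trivial.
\end{proof}

\begin{proposition}\label{abelian}
Every nontrivial distinguished abelian subgroup $P<\Gamma$ contains a nontrivial unipotent element.
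\end{proposition}

\begin{proof}
Suppose not. We may assume that the Zariski closure of $P$ is connected, so that it is a product ${\bf T}\times{\bf U}$ of a torus and a unipotent group. Every finite index subgroup of $P$ has the same Zariski closure, so $C_P$ normalizes $\bf T$ and $\bf U$. By rigidity of tori, a finite index subgroup $Z<C_P$ centralizes $\bf T$.

For $z\in Z$ and $\gamma\in P\cap z^{-1}Pz$, the element $z\gamma z^{-1}\gamma^{-1}$ lies in $P\cap{\bf U}$, which is trivial. So $z$ centralizes a finite index subgroup of $P$, and hence centralizes $P$ by Zariski density. Since $P$ is distinguished, this contradicts Lemma \ref{centralizer}.
\end{proof}

A rigid factor of $\Gamma$ need not be Zariski dense, and its Zariski closure is not known in advance to be reductive. The next proposition deals with this.

\begin{proposition}\label{rigid}
If $\Gamma$ is hyperbolic and has a distinguished subgroup $P$ that is a rigid hyperbolic group, then $\Gamma$ is a lattice.
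\end{proposition}

\begin{proof}
We may assume that the Zariski closure $\bf L$ of $P$ is connected, and that $P$ lies in the identity component $L$ of ${\bf L}({\bf R})$. Let $\mathfrak s$ be the quotient of the Lie algebra $\mathfrak l$ of $L$ by its radical and by the compact factors of the resulting semisimple algebra. Let $S$ be the identity component of $\Aut(\mathfrak s)$. The group $C_P$ normalizes $\bf L$, so there is a homomorphism
\[
\theta:C_P\to\Aut(\mathfrak s).
\]
Put $Z=\ker\theta$ and $Q=\theta(P)$. The subgroup $C_0=\theta^{-1}(S)$ has finite index in $C_P$.

The group $P\cap Z$ is discrete in an amenable Lie group. It is thus an amenable normal subgroup of $P$, and is trivial. Hence $Q\cong P$, and $Q$ is Zariski dense in $S$. It is also discrete. Indeed, by Auslander's theorem \cite[Theorem 8.24]{Ra}, the closure of the image of $P$ in the quotient of $L$ by its radical has solvable identity component. That component is normal by Zariski density, so it is trivial, and the remaining map to $S$ has compact kernel.

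For $z\in Z$ and $\gamma\in P\cap z^{-1}Pz$ we have $z\gamma z^{-1}\gamma^{-1}\in P\cap Z=1$. It follows that
\begin{equation}\label{Zcentral}
Z\text{ centralizes }{\bf L}.
\end{equation}

\medskip
\noindent{\bf Claim 1:} \emph{$S$ is simple, $Q$ is a cocompact arithmetic lattice in $S$, and $\theta(C_0)$ is dense.}

\medskip
\noindent{\bf Proof of Claim 1:} By Theorems \ref{LKM} and \ref{criterion}, applied to $Q<S$, the group $Q$ is a lattice in the closure $H$ of $\theta(C_0)$. If $H$ were discrete, then $PZ$ would have finite index in $C_P$. By (\ref{cosets}) we would have $C(\Gamma)=\Gamma FZ$ with $F$ finite, contrary to (\ref{Zcentral}) and Lemma \ref{centralizer}.

So the identity component of $H$ is a nontrivial factor $S_1$ of $S=S_1\times S_2$. It is open in $H$, so $Q\cap S_1$ is a lattice in $S_1$. The projection of $Q$ to $S_1$ normalizes this lattice, and therefore contains it with finite index. Hence $(Q\cap S_1)\times(Q\cap S_2)$ has finite index in $Q$. Since $Q$ is torsion-free and contains no ${\bf Z}^2$, we get $Q\cap S_2=1$, and then $S_2=1$ by Zariski density.

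Thus $Q$ is a lattice in $S$ commensurated by the dense subgroup $\theta(C_0)$, and so it is arithmetic. A one-ended lattice containing no ${\bf Z}^2$ is cocompact in a simple group of rank one. This proves the claim.

\medskip
\noindent{\bf Claim 2:} \emph{The Lie algebra $\mathfrak l'=[\mathfrak l,\mathfrak l]$ is semisimple.}

\medskip
\noindent{\bf Proof of Claim 2:} By the Zassenhaus lemma, a dense subgroup of $S$ contains a finitely generated non-discrete subgroup. So there is a finitely generated $\Delta$ with $Q<\Delta<\theta(C_0)$ and $[\Delta:Q]=\infty$. By (\ref{Zcentral}), the adjoint action of $\theta^{-1}(\Delta)$ on $\mathfrak l$ factors through $\Delta$. The Zariski closure of its image contains $\Ad({\bf L})|_{\mathfrak l}$ as a connected normal subgroup. By Theorem \ref{superrigid}, this subgroup is semisimple. So $\mathfrak l$ is semisimple modulo its centre, which proves the claim.

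\medskip
Let $N$ and $Z'$ be the normalizer and centralizer of $\mathfrak l'$ in $G$. Then $C_P<N$, and $N/Z'$ is an open subgroup of $\Aut(\mathfrak l')$. The algebra $\mathfrak l'$ is the sum of $\mathfrak s$ and a compact ideal, so $P$ has cocompact image in $N/Z'$ by Claim 1. Thus $N=PZ'B$ for a compact set $B\subset N$. Using (\ref{cosets}), we obtain a finite set $F\subset C(\Gamma)$ with
\begin{equation}\label{closedset}
C(\Gamma)\subset\Gamma FZ'B.
\end{equation}

We show that $\Gamma fZ'$ is closed for every $f\in C(\Gamma)$. The group $[P,P]$ is Zariski dense in the connected group ${\bf L}'=[{\bf L},{\bf L}]$, so $\Gamma\cap f[P,P]f^{-1}$ is Zariski dense in $f{\bf L}'f^{-1}$. Hence $fZ'f^{-1}$ is the centralizer of some finite tuple $\tau\in\Gamma^k$. The set $\Gamma fZ'f^{-1}$ is then the preimage, under $h\mapsto h\tau h^{-1}$, of the set of $\Gamma$--conjugates of $\tau$. That set lies in $\Gamma^k$ and so is closed.

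The right side of (\ref{closedset}) is therefore closed and dense, so it equals $G$. In particular countably many cosets of $N$ cover $G$, which forces $N=G$. So $G=G_1\times Z'$, where $G_1$ has Lie algebra $\mathfrak l'$. Since $\Gamma Z'$ is closed, the projection of $\Gamma$ to $G_1$ is closed and countable, hence discrete. The projection of $P$ is cocompact, so it has finite index in that of $\Gamma$. The kernel $\Gamma\cap Z'$ centralizes the nonabelian subgroup $[P,P]$ of the torsion-free hyperbolic group $\Gamma$, and so is trivial.

Thus $[\Gamma:P]<\infty$ and $\Gamma$ itself is rigid. Theorems \ref{LKM} and \ref{criterion} show that it is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
By hypothesis, $\Gamma$ has a one-ended factor $P$ that is not a surface group. If $P$ were not rigid, Lemma \ref{distinguished}(2) would give a distinguished infinite cyclic subgroup, and Proposition \ref{abelian} would give a nontrivial unipotent element. So $P$ is rigid. It is distinguished by Lemma \ref{distinguished}(1), and Proposition \ref{rigid} applies.
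\end{proof}

Note that the hypothesis on unipotents is not needed when some one-ended factor is rigid. The argument also gives the extension mentioned in the introduction.

\begin{theorem}\label{relhyp}
Theorem \ref{main}(a) holds with ``word hyperbolic'' replaced by ``finitely generated and hyperbolic relative to virtually abelian subgroups''.
\end{theorem}

\begin{proof}
If every peripheral subgroup is virtually cyclic, then $\Gamma$ is hyperbolic. Otherwise let $P$ be a peripheral subgroup containing ${\bf Z}^2$. Every virtually abelian subgroup of $\Gamma$ containing ${\bf Z}^2$ lies in a unique conjugate of a peripheral subgroup. The proof of Lemma \ref{distinguished}(1) therefore shows that $P$ is distinguished. An abelian subgroup of finite index in $P$ then contradicts Proposition \ref{abelian}.
\end{proof}

\subsection{The case that $\Gamma$ has a Cannon--Thurston map.}

We use the notation of \S\ref{S:CT} and fix a metric $\rho$ on $\partial\Gamma$. Again $\Gamma$ is torsion-free and $C(\Gamma)$ is dense.

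\begin{proposition}\label{quasiconvex}
Every distinguished, non-elementary, quasiconvex subgroup $P<\Gamma$ has finite index.
\end{proposition}

\begin{proof}
Each set $g\,\partial P\subset\partial\Gamma$, with $g\in C(\Gamma)$, is a $\Gamma$--translate of the limit set of one of finitely many quasiconvex subgroups. So for every $\varepsilon>0$, only finitely many of these sets have diameter greater than $\varepsilon$ \cite{GMRS}.

The group $P$ is discrete and contains a nonabelian free group, so it contains a loxodromic $\gamma$. By Lemma \ref{CT}, there is a neighbourhood $U$ of the identity in $G$ such that $\rho(g\gamma^+,g\gamma^-)$ is bounded away from zero for $g\in C(\Gamma)\cap U$. These elements therefore produce only finitely many sets $g\,\partial P$, and so they lie in finitely many cosets of the stabilizer of $\partial P$ in $C(\Gamma)$.

The closure of this stabilizer has nonempty interior, so the stabilizer is dense in $G$. It preserves the closed set $\pi(\partial P)$, which is consequently all of $\partial X$. Then $\partial P$ contains every simple point, so $\partial P=\partial\Gamma$. A quasiconvex subgroup with full limit set has finite index.
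\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Since $\Gamma$ is not free, it has a one-ended factor $P$. By Lemma \ref{distinguished} and Proposition \ref{quasiconvex}, we have $P=\Gamma$, and $\Gamma$ is rigid or a surface group. In the first case it is a lattice by Theorems \ref{LKM} and \ref{criterion}.

Suppose then that $\partial\Gamma$ is a circle. Homeomorphisms of a circle that converge to the identity on a dense set converge to it uniformly. By Lemma \ref{CT}, for each $\varepsilon>0$ there is thus a neighbourhood $U_\varepsilon$ of the identity in $G$ such that every element of $C(\Gamma)\cap U_\varepsilon$ moves every point of $\partial\Gamma$ by less than $\varepsilon$.

We deduce that $\pi$ is injective. Suppose $\pi(a)=\pi(b)$, and let $\xi$ be simple. Choose $h\in G$ with $h\pi(a)=\pi(\xi)$, and $g_n\in C(\Gamma)$ tending to $h$. By Lemma \ref{CT}, both $g_na$ and $g_nb$ tend to $\xi$. Fix $k$ such that $g_n^{-1}g_k\in U_\varepsilon$ for all $n\ge k$. Writing $a=(g_n^{-1}g_k)(g_k^{-1}g_na)$, and similarly for $b$, we get
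\[
\rho(a,b)\le2\varepsilon+\rho(g_k^{-1}g_na,\,g_k^{-1}g_nb).
\]
The last term tends to $0$ as $n\to\infty$, so $a=b$.

The image of $\pi$ is closed and $C(\Gamma)$--invariant, so $\pi$ is a homeomorphism. Hence $\partial X$ is a circle and $G=\PSL(2,{\bf R})$, in which every discrete surface group is cocompact.
\end{proof}

\section{Free groups}

We now prove Theorem \ref{example}. Hyperbolic graphs of surface groups or free groups with finite index edge groups were constructed by Min and by Ghosh and Mj; see \cite[\S1]{LMM}. We need an example that is linear over $\bf Z$. We obtain one by inserting long words into the relators, as in the construction of Rips \cite{Ri}, but in a triangular pattern that keeps the vertex group free.

\begin{lemma}\label{words}
Let $H_1,\dots,H_k$ be nonabelian subgroups of a finitely generated free group $\mathbb F$. There are $w_i\in\mathbb F$ with the following property. For all large $n$ there are reduced words $Z_i$ of length at least $n$, with $w_iZ_iw_i^{-1}\in H_i$, such that no word of length $\ell=3\lceil\sqrt n\,\rceil$ has two different occurrences in $Z_1^{\pm1},\dots,Z_k^{\pm1}$.
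\end{lemma}

\begin{proof}
Choose $w_i$ so that $w_i^{-1}H_iw_i$ contains a nontrivial cyclically reduced word $c$, and choose $b$ in this group not commuting with $c$. For large $j$, the reduced form $e$ of $c^jbc^j$ has the same first and last letters as $c$. So $p_i=ce$ and $q_i=ec$ are distinct words of equal length, and there is no cancellation in their positive products. Let $\lambda$ be the largest of these lengths. Form each $Z_i$ from $n$ blocks, chosen independently and uniformly from $\{p_i,q_i\}$.

If a word of length $\ell$ occurs twice, then a word of length $\ell/3$ occurs, up to inversion, in two disjoint intervals. Indeed, a reduced word cannot overlap its inverse. Two occurrences with the same orientation and shift less than $\ell/3$ make the word periodic, and then we may replace the shift by a multiple lying between $\ell/3$ and $2\ell/3$.

Fix two disjoint intervals of length $\ell/3$ and an orientation for each. The second contains at least $\ell/(3\lambda)-2$ whole blocks. Given all the other blocks, at most one choice of these makes the two words agree. There are $O(n^2)$ pairs of intervals, so the probability of a repetition is $O(n^22^{-\ell/(3\lambda)})$. This tends to $0$.
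\end{proof}

\begin{proposition}\label{smallcancellation}
There is a torsion-free, finitely presented $C'(1/6)$ group $\Lambda$ that commensurates a free subgroup $\mathbb F$ of rank two, with the indices $[\mathbb F:\mathbb F\cap g\mathbb Fg^{-1}]$, $g\in\Lambda$, unbounded.
\end{proposition}

\begin{proof}
Let $\mathbb F$ be free of rank two. Choose normal subgroups $\mathbb F'$ and $\mathbb F''$ with quotients $A_5$ and ${\bf Z}/60$. Both have rank $k=61$; let $x_1,\dots,x_k$ and $y_1,\dots,y_k$ be respective bases. Apply Lemma \ref{words} with $H_i=\langle x_{k-1},x_k\rangle$ for $i\le k-2$, and $H_i=\langle y_1,y_2\rangle$ for $i\ge k-1$. With $W_i=w_iZ_iw_i^{-1}$, set
\[
(u_i,v_i)=\begin{cases}(x_iW_i,\ y_i)&\text{if }i\le k-2,\\ (x_i,\ y_iW_i)&\text{if }i\ge k-1.\end{cases}
\]
The $u_i$ form a basis of $\mathbb F'$ and the $v_i$ form a basis of $\mathbb F''$. Hence
\[
\Lambda=\langle\,\mathbb F,t\mid tu_it^{-1}v_i^{-1},\ 1\le i\le k\,\rangle
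\]
is an HNN extension of $\mathbb F$ along finite index subgroups. It is torsion-free, and it contains and commensurates $\mathbb F$.

After reduction, the $i$th relator is a cyclic word made of two arcs. One is $Z_i^{\pm1}$ with a bounded number of letters removed from its ends, and the other has bounded length. These bounds do not depend on $n$. Given a piece and two of its occurrences, delete the letters that lie in a short arc in either occurrence. At most five intervals remain, and each occurs twice in the words $Z_j^{\pm1}$. So pieces have length at most $5\ell+O(1)$, while relators have length at least $n-O(1)$. The presentation is therefore $C'(1/6)$ for large $n$.

Suppose the indices are bounded. As $\mathbb F$ has finitely many subgroups of each index, $N=\bigcap_{g\in\Lambda}g\mathbb Fg^{-1}$ has finite index in $\mathbb F$. It lies in $\mathbb F\cap t^{-1}\mathbb Ft=\mathbb F'$ and in $\mathbb F\cap t\mathbb Ft^{-1}=\mathbb F''$, and $t$ induces an isomorphism $\mathbb F'/N\to\mathbb F''/N$. The Jordan--H\"older theorem for $\mathbb F/N$ then says that $A_5$ and ${\bf Z}/60$ have the same composition factors, which is false.
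\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Take $\mathbb F<\Lambda$ as in Proposition \ref{smallcancellation}. The group $\Lambda$ is hyperbolic and acts geometrically on a CAT(0) cube complex \cite{Wi}. So it is virtually special \cite{Ag}, and it embeds in some $\GL(r,{\bf Z})$ \cite{HW}.

Choose a finite index subgroup $\Lambda_1$ with connected Zariski closure. Consider the $\bf Q$--simple factors of the adjoint semisimple quotient of that closure. The kernels of the maps from $\Lambda_1$ to these factors intersect in a solvable normal subgroup, hence trivially. In a non-elementary torsion-free hyperbolic group, finitely many nontrivial normal subgroups always have nontrivial intersection. So $\Lambda_1$ maps injectively to one of the factors, say $\bf G$, and its image is Zariski dense and lies in an arithmetic subgroup.

Let $G$ be the product of the noncompact simple factors of the identity component of ${\bf G}({\bf R})$. After passing to a further finite index subgroup, $\Lambda_1$ is a subgroup of an irreducible arithmetic lattice in $G$. Put $\Gamma=\mathbb F\cap\Lambda_1$. This is a finitely generated free group of infinite index in $\Lambda_1$, and $\Lambda_1<C(\Gamma)$. The identity component of its Zariski closure in $\bf G$ is a nontrivial $\bf Q$--subgroup normalized by $\Lambda_1$, so $\Gamma$ is Zariski dense.

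Let $h$ run through representatives of the finitely many cosets $\Lambda_1h$ in $\Lambda$. For $g\in\Lambda_1$,
\[
[\mathbb F:\mathbb F\cap gh\mathbb F(gh)^{-1}]\le[\mathbb F:\Gamma]\,[\Gamma:\Gamma\cap g\Gamma g^{-1}]\,[\Gamma:\Gamma\cap h\mathbb Fh^{-1}].
\]
The left side is unbounded, so the indices $[\Gamma:\Gamma\cap g\Gamma g^{-1}]$ are unbounded too. Finally, if $\Gamma$ were commensurable with a normal subgroup $N$ of $C(\Gamma)$, these indices would be at most $[\Gamma:\Gamma\cap N]\,[N:\Gamma\cap N]$.
\end{proof}

\end{document}
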